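\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\y{\mathbf{y}}
\def\T{\mathcal{T}}
\def\E{\mathcal{E}}
\def\A{\mathfrak{a}}
\def\Op{\mathrm{Op}}

\begin{document}

\title[Gravity water waves without spatial decay]{The gravity water wave system in $3D$: global stability of the flat interface without spatial decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that perturbations of the flat interface that are small in an unweighted Sobolev space lead to global solutions of the three-dimensional gravity water wave system. These solutions stay bounded in the same space and scatter. This removes the localization hypothesis from the theorems of Germain--Masmoudi--Shatah and Wu, and upgrades an almost global result of Zheng to a global one.
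\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper concerns the long-time behavior of small solutions of the {\it gravity water wave} system in three dimensions. An inviscid, incompressible and irrotational fluid fills the region $\{(x,y)\in\R^2\times\R:y<h(t,x)\}$. Gravity is normalized to $1$ and there is no surface tension. If $\psi$ is the trace of the velocity potential $\phi$ on the interface, the equations are
\begin{equation}\label{WW}
\partial_th=G(h)\psi,\qquad
\partial_t\psi=-h-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla h|^2)B^2.
\end{equation}
Here $G(h)\psi=(\partial_y\phi-\nabla h\cdot\nabla\phi)|_{y=h}$ is the Dirichlet--Neumann operator, and
\begin{equation*}
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h
\end{equation*}
are the vertical and horizontal velocities at the interface. With $\Lambda=|D|^{1/2}$ and $u=h+i\Lambda\psi$, the linearized system is $(\partial_t+i\Lambda)u=0$.

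Our starting point is the work of Ionescu--Pausader \cite{IP} on the Euler--Poisson system. They extended the stability theorem of Guo \cite{Guo} to the plane, where linear waves decay only like $1/t$. Their proof couples an energy estimate, which allows slow growth, with a weighted norm of the linear profile, which produces decay. They point to \eqref{WW} as the closest relative of their problem. The same scheme, or its vector field counterpart, underlies the global results for \eqref{WW} of Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu2}, and the extensions to a flat bottom \cite{Wang} and to surface tension \cite{DIPP}. In all these works the decay comes from spatial localization of the data.

The equations and their energy are translation invariant, so localization is not a natural requirement. The basic question left by this scheme is whether smallness in a Sobolev space is already enough. For semilinear Klein--Gordon equations in the plane the answer is yes \cite{Sch}. For quasilinear ones, Hou--Yin \cite{HY} obtained global solutions under weak decay. Ifrim--Tataru \cite{IT} conjectured a positive answer for cubic quasilinear dispersive flows in dimension at least two, and proved it for a class of Schr\"odinger flows.

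For \eqref{WW}, the best result known to us is due to Zheng \cite{Zheng}. Unweighted data of size $\eps$ give solutions up to time $\exp(c\eps^{-2})$, and the solutions are global if the data are also small with a weight $|x|^\alpha$, $\alpha>0$. We show that no weight is needed. Let
\begin{equation*}
\mathcal N_s(t):=\|h(t)\|_{H^{s+1/2}}+\|\Lambda\psi(t)\|_{H^s}+\|V(t)\|_{H^s}+\|B(t)\|_{H^s}.
\end{equation*}

\begin{theorem}\label{MainThm}
There is $s_0$ such that for every $s\geq s_0$ there is $\eps_s>0$ with the following property. Assume that $\psi(0)\in L^2$ and $\eps:=\mathcal N_s(0)\leq\eps_s$. Then \eqref{WW} has a unique global solution with $(h,\psi)\in C(\R:H^{s+1/2})$ and $(V,B)\in C(\R:H^s)$, and
\begin{equation*}
\sup_{t\in\R}\mathcal N_s(t)+\|u\|_{L^3(\R:W^{2,\infty})}\lesssim\eps .
\end{equation*}
Moreover, there are $u_{\pm}\in H^s$ such that, for every $s'<s$,
\begin{equation*}
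\lim_{t\to\pm\infty}\big[\|e^{it\Lambda}u(t)-u_\pm\|_{H^{s'}}+\|u(t)\|_{W^{2,\infty}}\big]=0.
\end{equation*}
\end{theorem}

\begin{remark}
The smallness hypothesis holds if $u(0)$ is small in $H^{s+1}$. The condition $\psi(0)\in L^2$ is used only to quote the local theory, and the size of this norm plays no role. The data may consist, for example, of infinitely many wave packets at arbitrary distances from each other. We have not tried to optimize $s_0$.
\end{remark}

After a normal form transformation \cite{Sha}, the highest energy grows at a rate given by the square of an $L^\infty$ norm. In two dimensions the $L^2_tL^\infty_x$ Strichartz estimate fails by a logarithm, and this is the origin of the lifespan $\exp(c\eps^{-2})$. However, the highest frequencies are affected only by the low frequency waves that they actually meet. Following the general strategy of \cite{IT}, we therefore replace the $L^2_tL^\infty_x$ norm by bilinear $L^2_{t,x}$ norms. The proof has three ingredients.
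\begin{enumerate}
\item If a fixed number of derivatives may be lost, the equation can be treated as semilinear. It follows that $u$ is an absolutely convergent superposition of free waves, up to a quadratic term.
\item At the highest order no loss is allowed. We symmetrize the system, using the unknowns of Alazard--Burq--Zuily \cite{ABZ}, and remove the quadratic terms of order zero by a paradifferential normal form, in the spirit of \cite{AD,HITW,Zheng}. Every remaining term is a product of translates of one high frequency factor and at least two other factors.
\item It remains to bound the product of a free wave with the highest order unknown, in $L^2_{t,x}$. Short gravity waves are slower than long ones. We measure the largest amount of the long wave that a slow observer can still meet in the future. This quantity is bounded and satisfies a Hamilton--Jacobi inequality. Used as a weight in the energy identity, it gives the bilinear bound.
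\end{enumerate}
The weight in (3) acts like the ghost weight of Alinhac \cite{Ali}, and it takes the place of the interaction Morawetz identities of \cite{IT}.

In Section \ref{section2} we define the norms and reduce Theorem \ref{MainThm} to two propositions. Section \ref{Dispersive} carries out step (1), and Section \ref{Energy} carries out steps (2) and (3). Section \ref{technical} contains the analysis of the Dirichlet--Neumann operator and the symbolic calculus.

\section{Main definitions and propositions}\label{section2}

Let $\zeta=\nabla h$ and $L=\partial_t+V\cdot\nabla$. Let $a=-\partial_yP|_{y=h}$ be the Taylor coefficient, where $P$ is the pressure. We use the identities (compare \cite[Section 4]{ABZ})
\begin{equation}\label{ident}
\begin{gathered}
Lh=B,\qquad LV=-a\zeta,\qquad LB=a-1,\\
L\zeta=G(h)V+\zeta\, G(h)B,\qquad G(h)B=-\nabla\cdot V,\\
(1+|\zeta|^2)a=1+V\cdot G(h)V+B\,G(h)B-G(h)\big(h+\tfrac12|V|^2+\tfrac12B^2\big).
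\end{gathered}
\end{equation}
The first line consists of the kinematic condition and the Euler equations on the interface. The second follows by the chain rule, since $V$ and $B$ are traces of the harmonic functions $\nabla\phi$ and $\partial_y\phi$. The third is obtained by applying $\partial_y-\zeta\cdot\nabla$ to Bernoulli's law $P=-\partial_t\phi-\frac12|\nabla_{x,y}\phi|^2-y$.

Fix a smooth positive radial function $\kappa$ with $\kappa(\xi)=|\xi|^{1/2}$ for $|\xi|\geq1$, and set
\begin{equation*}
\y:=(\kappa(D)h,V,B),\qquad \y^{\rm lin}:=(\kappa(D)h,\nabla\psi,|D|\psi),\qquad \mathcal F:=(\partial_t+i\Lambda)u.
\end{equation*}
We write $f^+=f$ and $f^-=\overline f$.

Fix a smooth radial function $\chi$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. The letters $M,N$ denote dyadic numbers. Let $\dot P_M=\chi(D/M)-\chi(2D/M)$, let $P_M=\dot P_M$ for $M\geq2$, and let $P_1=\chi(D)$. We write $L^qL^p$ for $L^q([0,T]:L^p(\R^2))$. For a norm $E$ let
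\begin{equation*}
\|f\|_{E,\rho}:=\sum_{M\geq1}M^\rho\|P_Mf\|_E,\qquad
\|f\|^\bullet_{E,\rho}:=\sum_{M\in2^{\mathbb Z}}\langle M\rangle^\rho\|\dot P_Mf\|_E.
\end{equation*}
Notice that $\|f\|_{E,\rho}\lesssim\|f\|^\bullet_{E,\rho}$ and $\|\Lambda f\|^\bullet_{E,\rho}\lesssim\|f\|_{E,\rho+1}$. Implicit constants may depend on $s$, but not on $T$, $M$, $N$.

\subsection{The spaces}
A {\it free wave of frequency $M$} is a function $\varphi=e^{-it\Lambda}\dot P_M\varphi_0$ with $\|\varphi_0\|_{L^2}\leq1$. For a constant $\sigma$, fixed in \eqref{constants} below, and $R\in(0,\infty]$, let
\begin{equation*}
\|\Phi\|_{Y_R}:=\|\Phi\|_{L^\infty L^2}+\sup_{M\leq R}\ \sup_{\varphi}\ \frac{\|\varphi\Phi\|_{L^2L^2}}{M^{1/4}\langle M\rangle^{\sigma}},\qquad Y:=Y_\infty,
\end{equation*}
where the inner supremum is over free waves of frequency $M$. This norm is used for the highest frequency. For coefficients and error terms we use
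\begin{equation*}
\begin{gathered}
\|f\|_X:=\sup_{\|\Phi\|_Y\leq1}\|f\Phi\|_{L^2L^2},\qquad
\|f\|_{Y^*}:=\sup_{\|\Phi\|_Y\leq1}\|f\Phi\|_{L^1L^1},\\
\|f\|_{X_2}:=\sup_{\|\Phi\|_Y\leq1}\|f\Phi\|_{Y^*}.
\end{gathered}
\end{equation*}
All these norms are monotone in $|f|$ and invariant under translations in $x$. By the Cauchy--Schwarz inequality, the inclusions
\begin{equation}\label{Holder}
\begin{gathered}
X\cdot X\subset X_2,\qquad X\cdot Y\subset L^2L^2,\qquad X\cdot L^2L^2\subset Y^*,\\
X_2\cdot Y\subset Y^*,\qquad L^2L^\infty\subset X
\end{gathered}
\end{equation}
hold with constant $1$.

\subsection{Multilinear series}\label{series}
If
$S(f_1,\dots,f_n)(x)=\int\prod_jf_j(x-y_j)\,d\nu(y_1,\dots,y_n)$,
we let $|S|$ be the total variation of the measure $\nu$. Any H\"older-type inequality between translation invariant norms then holds for $S$, with the constant multiplied by $|S|$.

A {\it series} in a vector-valued function $w$ is a sum $F=\sum_{n\geq1}F_n(w,\dots,w)$ of translation invariant multilinear operators. For $\vec M=(M_1,\dots,M_n)$, $M_j\geq1$, let $F_n[\vec M]=F_n(P_{M_1}\cdot,\dots,P_{M_n}\cdot)$. Let $M_*$ be the largest $M_j$, and let $\pi$ be the product of the other $n-1$.

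We say that $F\in\T_k$ if $F_n=0$ for $n<k$ and, for some $C$ and $K$,
\begin{equation}\label{Tclass}
|F_n[\vec M]|\leq C^n(M_1\cdots M_n)^K.
\end{equation}
We say that $F\in\T_k^d$ if, in addition,
\begin{equation}\label{Tdclass}
|F_n[\vec M]|\leq C^nM_*^d\,\pi^K.
\end{equation}
The index $k$ is omitted when $k=1$.

The output of $F_n[\vec M]$ has spectrum in $\{|\xi|\leq2nM_*\}$. Call $\vec M$ {\it separated} if $M_*\geq100n$ and $M_*\geq100nM_j$ for all the other $M_j$. In that case the output has frequency comparable to $M_*$. Otherwise $M_*\leq100n\pi$, and \eqref{Tdclass} follows from \eqref{Tclass} with larger constants. So \eqref{Tdclass} has to be checked only for separated $\vec M$.

The following facts are now immediate. The class $\T$ is stable under products, substitution, composition with analytic functions vanishing at $0$, and the operators $\nabla$, $|D|$, $\Lambda$. The class $\T^d$ is stable under products and analytic functions, and $\nabla\T^d\subset\T^{d+1}$.

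Suppose that $F\in\T_k$ and $\rho\geq1$, and that $E,E'$ are monotone translation invariant norms with $\|f_1\cdots f_k\|_{E'}\leq\prod_j\|f_j\|_E$. Placing $k$ inputs in $E$ and the others in $L^\infty:=L^\infty L^\infty$, we get
\begin{equation}\label{evaluate}
\|F\|_{E',\rho}\lesssim\|w\|^k_{E\cap L^\infty,\rho+K},
\end{equation}
provided that the right-hand side is small.

By Lemma \ref{DN} and \eqref{WW}, as series in $(u,\overline u)$,
\begin{equation}\label{useries}
\y\in\T_1,\qquad\y-\y^{\rm lin}\in\T_2,\qquad \mathcal F\in\Lambda\T_2.
\end{equation}
By Lemma \ref{DN} and \eqref{ident}, as series in $\y$,
\begin{equation}\label{yseries}
V,B\in\T^0,\quad\zeta\in\T^{1/2},\quad G(h)V,\ G(h)B,\ a-1\in\T^1,\quad\partial_t\y\in\T.
\end{equation}
For $a-1$ we used that $G(h)f\in\T^1$ whenever $f\in\T^0$. This follows from Lemma \ref{DN} (ii) by looking at separated frequencies.

Only finitely many series, or families of series with uniform constants, occur in the paper, and none depends on $s$ or $\sigma$. From now on $K\geq1$ is an absolute constant that is large enough for all of them. We set
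\begin{equation}\label{constants}
\sigma:=7K+63,\qquad s_0:=20K+200,\qquad r:=s-6K-60.
\end{equation}

\subsection{The main propositions}
We use the local theory of \cite[Theorem 1.2]{ABZ}, which builds on \cite{Wu1} and includes infinite depth.

\begin{proposition}\label{Local}
Let $s>2$. Assume that $(h,\psi,V,B)(0)\in H^{s+1/2}\times H^{s+1/2}\times H^s\times H^s$ and $a(0)\geq1/2$. Then \eqref{WW} has a unique solution, continuous with values in this space, on a time interval whose length is bounded below in terms of the norm of the data.
\end{proposition}

In the next two propositions, $s\geq s_0$, $\eps$ is sufficiently small, and $(h,\psi)$ is such a solution on $[0,T]$ with
\begin{equation}\label{boot}
\mathcal N_s(0)\leq\eps,\qquad\sup_{t\in[0,T]}\mathcal N_s(t)\leq\eps_1:=\eps^{3/4}.
\end{equation}

\begin{proposition}\label{PropDisp}
We have $u=\widetilde u+\mathcal Q(u,u)$, where $\mathcal Q$ is bilinear in $(u,\overline u)$, and
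\begin{gather}
\|\mathcal Q(u,u)(t)\|_{H^{r+1}}\lesssim\|u(t)\|_{H^s}\|u(t)\|^\bullet_{L^\infty,0},\qquad
\|(\partial_t+i\Lambda)\widetilde u\|_{L^1H^{r+1}}\lesssim\eps^2,\label{d1}\\
\|u\|_{L^\infty H^r}+\|u\|^\bullet_{L^3L^\infty,r-2}\lesssim\eps,\label{d2}\\
\|P_N\y\|_{L^4L^4}+\|P_N\y\|_{L^\infty L^2}\lesssim\eps N^{-s+\sigma-1}\qquad(N\geq1),\label{d3}\\
\|u\|^\bullet_{X\cap L^\infty,4K}+\|\y\|_{X\cap L^\infty,4K}\lesssim\eps,\quad
\|\mathcal F\|^\bullet_{X_2,4K}+\|\y-\y^{\rm lin}\|_{X_2,4K}\lesssim\eps^2.\label{d4}
\end{gather}
\end{proposition}

\begin{proposition}\label{PropEnergy}
We have $\sup_{t\in[0,T]}\mathcal N_s(t)\lesssim\eps$.
\end{proposition}

\subsection{Proof of Theorem \ref{MainThm}}
By time reversibility we may assume $t\geq0$. Proposition \ref{PropEnergy} improves \eqref{boot}. By continuity, $\mathcal N_s(t)\lesssim\eps$ as long as the solution exists. In particular $a\geq1/2$, and $\|\psi(t)\|_{L^2}$ grows at most linearly by \eqref{WW}. Proposition \ref{Local} then shows that the solution is global, and \eqref{d1}--\eqref{d2} hold with $T=\infty$.

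For each $M$, the function $t\mapsto\|\dot P_Mu(t)\|_{L^\infty}$ is Lipschitz and belongs to $L^3$, so it tends to zero. The $H^s$ bound and dominated convergence give $\|u(t)\|^\bullet_{L^\infty,2}\to0$. By \eqref{d1}, $\mathcal Q(u,u)(t)\to0$ in $L^2$ and $e^{it\Lambda}\widetilde u(t)$ converges in $L^2$. Interpolation with the $H^s$ bound gives convergence of $e^{it\Lambda}u(t)$ in $H^{s'}$. \qed

\section{Proof of Proposition \ref{PropDisp}}\label{Dispersive}

The Hessian of $|\xi|^{1/2}$ is nondegenerate, so
$\|e^{-it\Lambda}\dot P_M\|_{L^1\to L^\infty}\lesssim M^2\langle M^{1/2}t\rangle^{-1}$.
By \cite{KT}, free waves of frequency $M$ satisfy
\begin{equation}\label{Str}
\|\varphi\|_{L^qL^p}\lesssim M^{3/(2q)},\qquad 1/q+1/p=1/2,\quad q>2.
\end{equation}

{\bf Step 1.} We remove the quadratic terms. By \eqref{G1}, the quadratic part of $\mathcal F$ is
\begin{equation*}
-\nabla\cdot(h\nabla\psi)-|D|(h|D|\psi)+\tfrac i2\Lambda\big[(|D|\psi)^2-|\nabla\psi|^2\big].
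\end{equation*}
Localize the input frequencies $\eta,\xi$ to $M_1,M_2$ and the output frequency to $M_0$, using the projections $\dot P$. Let $M_{\min}$ and $M_{\max}$ be the smallest and largest of the three. In the sense of Lemma \ref{Phase}, the symbols
\begin{equation*}
(\xi+\eta)\cdot\xi-|\xi+\eta||\xi|\qquad\text{and}\qquad|\xi||\eta|+\xi\cdot\eta
\end{equation*}
have size $M_{\min}M_{\max}$, because each vanishes when any one of the three frequencies vanishes. Expressing $h$ and $\psi$ in terms of $u^\pm$, we obtain bilinear operators in $(u^\mu,u^\nu)$ whose symbols $m_{\mu\nu}$ have size $(M_{\min}M_0M_{\max})^{1/2}$.

Let $\mathcal Q$ be the sum of the operators with symbols $m_{\mu\nu}/(i\Phi_{\mu\nu})$, where
\begin{equation}\label{phase}
\Phi_{\mu\nu}(\eta,\xi):=\Lambda(\xi+\eta)-\mu\Lambda(\eta)-\nu\Lambda(\xi).
\end{equation}
By Lemma \ref{Phase}, the localized pieces of $\mathcal Q$ have kernels of mass $O((M_0M_{\max})^{1/2})$. Hence, whenever $E\cdot E'\subset E''$ and $\rho\geq0$,
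\begin{equation}\label{Qbound}
\|\dot P_M\mathcal Q(f,g)\|_{E''}\lesssim M^{1/2}\langle M\rangle^{-\rho}\|f\|^\bullet_{E,\rho+1}\|g\|^\bullet_{E',\rho+1}.
\end{equation}
Placing the higher frequency input in $L^2$ and the other in $L^\infty$, we also get the first bound in \eqref{d1}. The function $\widetilde u=u-\mathcal Q(u,u)$ satisfies
\begin{equation}\label{cubic}
(\partial_t+i\Lambda)\widetilde u=\mathcal F_{\geq3}-\mathcal Q(\mathcal F,u)-\mathcal Q(u,\mathcal F),
\end{equation}
where $\mathcal F_{\geq3}\in\Lambda\T_3$ is the part of $\mathcal F$ of degree at least three.

{\bf Step 2.} Let
\begin{equation*}
\beta(T):=\sup_{M\in2^{\mathbb Z}}M^{-1/2}\langle M\rangle^r\|\dot P_Mu\|_{L^{5/2}L^{10}}.
\end{equation*}
Since $u\in C([0,T]:H^s)$, this is a continuous function of $T$ that vanishes at $T=0$. Assume that $\beta(T)\leq\eps_1$. We interpolate with the bound in $L^\infty H^s$. For $(q,p)$ as in \eqref{Str}, with $q\geq3$ and $\theta=5/(2q)\leq5/6$, this gives
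\begin{equation*}
\|\dot P_Mu\|_{L^qL^p}\lesssim\eps_1M^{\theta/2}\langle M\rangle^{-r-K-10}.
\end{equation*}
Using also Bernstein's inequality,
\begin{equation*}
\|u\|^\bullet_{E,r+K+8}\lesssim\eps_1,\qquad E\in\{L^3L^6,\ L^4L^\infty,\ L^5L^{20},\ L^\infty\}.
\end{equation*}
By \eqref{evaluate} and \eqref{useries},
\begin{equation*}
\|\mathcal F\|^\bullet_{L^{3/2}L^3,r+7}\lesssim\eps_1^2,\qquad\|\mathcal F_{\geq3}\|_{L^1L^2,r+7}\lesssim\eps_1^3.
\end{equation*}
Then \eqref{Qbound} shows that the right-hand side of \eqref{cubic} is $O(\eps_1^3)$ in $L^1H^{r+1}$, and that
\begin{equation}\label{Qsmall}
\|\dot P_M\mathcal Q(u,u)\|_{L^{5/2}L^{10}\cap L^2L^\infty}\lesssim\eps_1^2M^{1/2}\langle M\rangle^{-r-3}.
\end{equation}
Duhamel's formula and \eqref{Str} give
\begin{equation*}
\beta(T)+\|u\|_{L^\infty H^r}\lesssim\eps+\eps_1^2\lesssim\eps.
\end{equation*}
By continuity, the assumption $\beta(T)\leq\eps_1$ can be dropped. This proves \eqref{d1}.

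{\bf Step 3.} Interpolating the improved bounds, we obtain $\|u\|^\bullet_{L^qL^p,r-1}\lesssim\eps$ for $q=3,4$, and $\|u\|^\bullet_{L^\infty,r-2}\lesssim\eps$. This gives \eqref{d2}. It also gives \eqref{d3}, by \eqref{evaluate}, \eqref{useries} and \eqref{constants}.

By definition, a free wave of frequency $M$ has $X$ norm at most $M^{1/4}\langle M\rangle^\sigma$. The same holds for its restriction to a time interval. Duhamel's formula therefore gives
$\|\dot P_M\widetilde u\|_X\lesssim\eps M^{1/4}\langle M\rangle^{\sigma-r-1}$.
Together with \eqref{Qsmall} and $L^2L^\infty\subset X$, this shows that $\|u\|^\bullet_{X,r-\sigma-1}\lesssim\eps$. Since $r-\sigma-1\geq5K+1$, the bounds \eqref{d4} follow from \eqref{Holder}, \eqref{evaluate} and \eqref{useries}. \qed

\section{Proof of Proposition \ref{PropEnergy}}\label{Energy}

In this section all series are series in $\y$, and $N$ is large. Write $f_<:=\chi(2^{20}D/N)f$. A family of series $F$, indexed by $N$, belongs to $\E_k^d$ if $F_n=0$ for $n<k$, its output has spectrum in
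$\mathcal A_N:=\{N/100\leq|\xi|\leq100N\}$, and
\begin{equation}\label{Eclass}
|F_n[\vec M]|\leq C^nN^d(M_*/N)^K\pi^K.
\end{equation}
Such pieces vanish unless $M_*\geq N/(200n)$. We multiply only a bounded number of times by coefficients $f_<$, so the spectra below stay in $\mathcal A_N$. The rules for computing in these classes are in Lemma \ref{Calculus}.

We measure the solution by
\begin{equation*}
\alpha_N:=N^s\|P_N\y\|_Y,\qquad\A_N:=\sum_{M\geq1}\min(M/N,N/M)\,\alpha_M.
\end{equation*}
We define $\A_N^0$ in the same way, starting from $N^s\|P_N\y(0)\|_{L^2}$. Free waves of frequency $M$ are bounded by $CM$, so the sequence $\alpha_N$ is bounded, with a bound that for now depends on $T$.

In a piece $F_n[\vec M]$, place the input of frequency $M_*$ in $Y$, at most two other inputs in $X$, and the rest in $L^\infty$. Since $s\geq K+1$, \eqref{Holder} and \eqref{d4} give
\begin{equation}\label{Ebounds}
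\begin{aligned}
N^s\|F\|_Y&\lesssim\A_N,\quad N^s\|F(0)\|_{L^2}\lesssim\A_N^0&&\text{if }F\in\E^0_1,\\
N^s\|F\|_{Y\cap L^2L^2}&\lesssim\eps\A_N&&\text{if }F\in\E^0_2,\\
N^s\|F\|_{Y^*}&\lesssim\eps^2\A_N&&\text{if }F\in\E^0_3.
\end{aligned}
\end{equation}

\subsection{Renormalizations}\label{renorm}
Let $b=(\zeta,a-1)$ and
\begin{equation*}
\lambda:=\sqrt{(1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2},\qquad q:=\sqrt{a/\lambda},\qquad\Sigma:=\sqrt{a\lambda}.
\end{equation*}
Each of these symbols is a power series $p=\sum_\gamma b^\gamma p_\gamma(\xi)$. The $p_\gamma$ are real, even and homogeneous of a fixed degree $e$, and any fixed number of their derivatives is bounded by $C^{|\gamma|+1}$ on the unit circle. We set
\begin{equation*}
\Op(p):=\sum_\gamma(b^\gamma)_<\,p_\gamma(D),
\end{equation*}
with $p_\gamma$ smoothly and radially cut off outside $\{2^{-10}N\leq|\xi|\leq2^{10}N\}$. Let $L_N=\partial_t+V_<\cdot\nabla$. By Lemma \ref{Calculus} and \eqref{yseries}, for $F\in\E^d$ and a second symbol $p'$ of degree $e'$,
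\begin{equation}\label{Oprules}
\begin{gathered}
\Op(p)F\in\E^{d+e},\qquad[L_N,\Op(p)]F\in\E_2^{d+e},\\
(\Op(p)-\Op(p)^*)F\in\E_2^{d+e-1},\\
(\Op(p)\Op(p')-\Op(pp'))F\in\E_2^{d+e+e'-1}.
\end{gathered}
\end{equation}
Define
\begin{equation*}
\begin{gathered}
W:=P_NV+\zeta_<P_NB,\qquad Z_N:=W-i\,\Op(q)P_N\zeta,\\
\Sigma_N:=\tfrac12\big(\Op(\Sigma)+\Op(\Sigma)^*\big),\qquad
\mathcal L_N:=L_N+\tfrac12\nabla\cdot V_<+i\Sigma_N.
\end{gathered}
\end{equation*}
The operator $\Sigma_N$ is self-adjoint and commutes with complex conjugation.

\begin{lemma}\label{Sym}
We have $Z_N\in\E_1^0$, and along the solution $\mathcal L_NZ_N=R_N$ with $R_N\in\E_2^0$. Moreover, there are matrix multipliers $m_\pm$, homogeneous of degree $0$, such that
\begin{equation}\label{invert}
P_N\y=m_+(D)Z_N+m_-(D)\overline{Z_N}\quad\mod\E_2^0.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{yseries} and \eqref{Oprules}. If $g\in\T^d$ and $d\geq0$, then Lemma \ref{Calculus} (iii), applied to $V\cdot\nabla g$, gives $L_NP_Ng=P_NLg$ modulo $\E_2^d$.

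We apply this to $g=\zeta$. Using \eqref{ident} and Lemma \ref{Calculus} (iii), (iv), (ii), in this order,
\begin{equation*}
\begin{split}
L_NP_N\zeta&=P_NG(h)V+\zeta_<P_NG(h)B\\
&=\Op(\lambda)P_NV+\zeta_<\Op(\lambda)P_NB=\Op(\lambda)W\quad\mod\E_2^{1/2}.
\end{split}
\end{equation*}
Next we apply it to $g=V$ and $g=B$. Since $a-1$ and $\zeta$ are in $\T^1$, Lemma \ref{Calculus} (iii) gives
\begin{equation*}
L_NW=-P_N(a\zeta)+\zeta_<P_Na=-a_<P_N\zeta\quad\mod\E_2^0.
\end{equation*}
Now $q\lambda=\Sigma$ and $\Sigma q=a$. By \eqref{Oprules},
\begin{equation*}
L_NZ_N=-a_<P_N\zeta-i\,\Op(\Sigma)W=-i\Sigma_NZ_N\quad\mod\E_2^0.
\end{equation*}
Since $(\nabla\cdot V_<)Z_N\in\E_2^0$, this proves the second claim.

Finally, modulo $\E_2^0$ we have $P_NV=\Re Z_N$ and $\Lambda^{-1}P_N\zeta=-\Im Z_N$. These determine $P_NV$ and $\kappa(D)P_Nh$. Since $(G(h)-|D|)B\in\T_2^1$, \eqref{ident} gives $P_NB=-|D|^{-1}\nabla\cdot P_NV$ modulo $\E_2^0$.
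\end{proof}

The quadratic part of $R_N$ is not controlled in $Y^*$. We remove it by a normal form that commutes with the principal part of $\mathcal L_N$, up to acceptable errors.

\begin{lemma}\label{NF}
There is $J_N$, with spectrum in $\mathcal A_N$, such that
\begin{equation*}
\begin{gathered}
N^s\|J_N\|_Y\lesssim\eps\A_N,\qquad N^s\|J_N(0)\|_{L^2}\lesssim\A_N^0,\\
N^s\|\mathcal L_N(Z_N-J_N)\|_{Y^*}\lesssim\eps^2\A_N.
\end{gathered}
\end{equation*}
\end{lemma}

\begin{proof}
Call a term {\it negligible} if its $Y^*$ norm is $O(\eps^2N^{-s}\A_N)$. By \eqref{Ebounds}, the terms of degree at least three in $R_N$ are negligible. Sums over $N'\gtrsim N$ below converge because $\A_{N'}\lesssim(N'/N)\A_N$.

{\bf Step 1.} Decompose the quadratic part of $R_N$ according to the frequency $N'\gtrsim N$ of the higher input. In the lower input, replace $\y$ by $\y^{\rm lin}$. The error is negligible by \eqref{d4} and $X_2\cdot Y\subset Y^*$. In the higher input, replace $P_{N'}\y$ using \eqref{invert}. The error is negligible by \eqref{Ebounds} and $X\cdot L^2L^2\subset Y^*$. Thus, up to negligible terms,
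\begin{equation*}
R_N=\sum_{\mu,\nu\in\{+,-\}}\ \sum_{N'\gtrsim N}\ \sum_{M\leq N'}\mathcal R^{\mu\nu}_{M,N'}(\dot P_Mu^\mu,Z_{N'}^\nu).
\end{equation*}
Here $M\in2^{\mathbb Z}$, and the bilinear operators have output in $\mathcal A_N$. There are two cases.

In {\it Case I}, $M\leq2^{-30}N$. Then $N/8\leq N'\leq8N$. We claim that the symbol $m(\eta,\xi)$ of $\mathcal R^{\mu\nu}_{M,N'}$ satisfies
\begin{equation}\label{msymb}
|\partial_\eta^\beta\partial_\xi^\gamma m(\eta,\xi)|\lesssim_{\beta,\gamma}M^{1/2-|\beta|}\langle M\rangle^KN^{-|\gamma|},\qquad|\eta|\approx M.
\end{equation}
In {\it Case II}, $M>2^{-30}N$. Then $M\approx N'$, and the kernel has mass $O(M^{2K+1})$ by \eqref{Eclass}.

To prove \eqref{msymb}, recall the proof of Lemma \ref{Sym}. The quadratic part of $R_N$ is a finite sum of terms, each built from one product, homogeneous multipliers, and cutoffs at scale $N$. The low frequency input enters through $V$, $B$, $\zeta$, $|D|h$ or their derivatives, or else as the factor $h$ in \eqref{G1}. In the last case the symbol is smooth near $\eta=0$ and vanishes there.

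Hence each term has a symbol of the form $p(\eta)N^em_0(\eta/N,\xi/N)$. Here $m_0$ is smooth, compactly supported in its second variable, and independent of $N$. The factor $p$ is smooth away from $0$ and homogeneous of degree at least $1/2$. Expand each $m_0$ by Taylor's formula in $\eta/N$ until the power of $N$ is nonpositive. The remainders satisfy \eqref{msymb}. What is left is a finite sum of positive powers of $N$, with coefficients depending only on $(\eta,\xi/N)$. By \eqref{Eclass} with $d=0$, the full symbol stays bounded as $N\to\infty$ with $(\eta,\xi/N)$ fixed. So these coefficients vanish, and \eqref{msymb} follows.

{\bf Step 2.} Fix $\mu,\nu,M,N'$. Let $\mathcal R=\mathcal R^{\mu\nu}_{M,N'}$, $f=\dot P_Mu^\mu$ and $g=Z^\nu_{N'}$. Let $\mathcal J$ be the operator with symbol $m/(i\Phi_{\mu\nu})$, see \eqref{phase}. We define $J_N$ as the sum of all the terms $\mathcal J(f,g)$. By Lemma \ref{Phase}, the kernel of $\mathcal J$ has mass $O(\langle M\rangle^{2K+1})$ in both cases. The first two bounds in the lemma follow from \eqref{d4} and \eqref{Ebounds}.

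Let $\Sigma'=\Sigma_N-\Lambda$. On the functions considered here, this operator contains only the terms with $|\gamma|\geq1$. Their coefficients satisfy $\|(b^\gamma)_<\|_{X\cap L^\infty}\leq(C\eps)^{|\gamma|}$. By Lemma \ref{Sym},
\begin{equation*}
(\partial_t+i\nu\Lambda)g=-V_<\cdot\nabla g-i\nu\Sigma'g+g',
\end{equation*}
where $g'\in\E_2^0$ and the coefficients are truncated at frequency $N'$. In Case I we may truncate them at frequency $N$ instead, by Lemma \ref{Calculus} (ii). Therefore
\begin{equation}\label{nfid}
\begin{split}
\mathcal L_N\mathcal J(f,g)-\mathcal R(f,g)={}&\mathcal J(\dot P_M\mathcal F^\mu,g)+\mathcal J(f,g')+\tfrac12(\nabla\cdot V_<)\mathcal J(f,g)\\
&+\big\{V_<\cdot\nabla\mathcal J(f,g)-\mathcal J(f,V_<\cdot\nabla g)\big\}\\
&+i\big\{\Sigma'\mathcal J(f,g)-\nu\mathcal J(f,\Sigma'g)\big\}.
\end{split}
\end{equation}
The three terms in the first line belong to $X_2\cdot Y$, $X\cdot L^2L^2$ and $X\cdot X\cdot Y$, respectively. Their sums over $M,N'$ are negligible by \eqref{d4} and \eqref{Ebounds}. In Case II, each term in braces belongs to $X\cdot X\cdot Y$, with a loss of at most $N'\approx M$. This loss is absorbed by the regularity of $u$ in \eqref{d4}.

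{\bf Step 3.} It remains to treat the braces in Case I. Taking the Fourier transform of the symbol in $\eta$ only, we write
\begin{equation*}
\mathcal J(f,g)=\int_{\R^2}f(\cdot-y)\,m_y(D)g\,dy.
\end{equation*}
By \eqref{msymb} and Lemma \ref{Phase}, $m_y$ is a symbol localized at frequency $N$, with seminorms $O(M^2\langle My\rangle^{-3}\langle M\rangle^K)$. Its order is $0$ if $\nu=+$, and $-1/2$ if $\nu=-$. It suffices to treat one product $f\,m(D)g$.

The first brace equals
\begin{equation*}
(V_<\cdot\nabla f)\,m(D)g+f\,[V_<\cdot\nabla,m(D)]g.
\end{equation*}
The first term is in $X\cdot X\cdot Y$. The second is in $X\cdot L^2L^2$, because the commutator term belongs to $\E_2^0$.

If $\nu=-$, the order $-1/2$ of $m$ compensates for the order $1/2$ of $\Sigma'$. Both terms in the second brace are then in $X\cdot X\cdot Y$. If $\nu=+$, the second brace equals
\begin{equation*}
[\Sigma',f]\,m(D)g+f\,[\Sigma',m(D)]g.
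\end{equation*}
Here $[\Sigma',m(D)]g\in\E_2^{-1/2}$. By \eqref{commutator}, the first term is a superposition, of total mass $O(N^{-1/2})$, of products of translates of $\nabla f$, $(b^\gamma)_<$ and $g$, with $|\gamma|\geq1$. So it is in $X\cdot X\cdot Y$. All these terms are negligible after summation in $M$, by \eqref{d4}.
\end{proof}

\subsection{Estimates}\label{estim}
The next lemma replaces the missing $L^2_tL^\infty_x$ estimate.

\begin{lemma}\label{Ghost}
There is an absolute constant $c>0$ such that, if $Z\in C^1([0,T]:L^2)$ has spectrum in $\mathcal A_N$, then
\begin{equation*}
\|Z\|^2_{Y_{cN}}\lesssim\|Z(0)\|^2_{L^2}+\|\mathcal L_NZ\|_{Y^*}\|Z\|_Y+\eps^2\|Z\|_Y^2.
\end{equation*}
\end{lemma}

\begin{proof}
For a bounded real Lipschitz function $w(t,x)$,
\begin{equation}\label{weighted}
\begin{split}
\frac d{dt}\int w|Z|^2={}&\int(\partial_tw+V_<\cdot\nabla w)|Z|^2-i\big\langle[w,\Sigma_N]Z,Z\big\rangle\\
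&+2\Re\int w\,\mathcal L_NZ\cdot\overline Z.
\end{split}
\end{equation}
The choice $w=1$ gives the bound on $\|Z\|_{L^\infty L^2}$. Now let $\varphi$ be a free wave of frequency $M\leq cN$.

{\bf Step 1.} Let $v:=M^{-1/2}/10$. On the support of $\dot P_M$ the group speed is at least $3v$. By integration by parts, the kernel of $e^{-it\Lambda}\dot P_M^2$ is $O(M^2\langle M^{1/2}t\rangle^{-2})$ in the region $|x|\leq v|t|$. The $TT^*$ argument and Schur's test then give
\begin{equation}\label{curve}
\int_0^T|\varphi(t,\Gamma(t))|^2\,dt\lesssim M^{3/2}
\end{equation}
for every Lipschitz curve $\Gamma$ in $\R^2$ with $|\dot\Gamma|\leq v$.

{\bf Step 2.} Define
\begin{equation*}
w_0(t,x):=\sup\Big\{\int_t^T|\varphi(t',\Gamma(t'))|^2\,dt':\ \Gamma(t)=x,\ |\dot\Gamma|\leq v\Big\}.
\end{equation*}
By \eqref{curve}, $0\leq w_0\lesssim M^{3/2}$. The function $w_0$ is Lipschitz, since $|\varphi|^2$ is bounded and Lipschitz and $T<\infty$. For any unit vector $e$, a curve may start with velocity $ve$. Hence
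\begin{equation*}
w_0(t,x)\geq\int_0^\tau|\varphi(t+\tau',x+\tau've)|^2\,d\tau'+w_0(t+\tau,x+\tau ve).
\end{equation*}
Letting $\tau\to0$, we obtain, almost everywhere,
\begin{equation*}
\partial_tw_0+v|\nabla w_0|+|\varphi|^2\leq0.
\end{equation*}
Let $\varrho(x)=M^2\langle Mx\rangle^{-3}$, and set $w:=\varrho*w_0$ and $g:=\varrho*(|\varphi|^2+v|\nabla w_0|)$. Then
\begin{equation*}
\begin{gathered}
0\leq w\lesssim M^{3/2},\qquad|\nabla w|\lesssim M^{5/2},\qquad\partial_tw\leq-g,\qquad v|\nabla w|\leq g,\\
|\varphi|^2\lesssim g,\qquad g(t,x')\lesssim\langle M(x-x')\rangle^3g(t,x).
\end{gathered}
\end{equation*}
The bound $|\varphi|^2\lesssim g$ holds because $\varphi$ has spectrum in $\{|\xi|\leq2M\}$.

{\bf Step 3.} We use this weight in \eqref{weighted}. The kernel of $\Sigma_N$ is $O(N^{5/2}\langle N(x-x')\rangle^{-10})$, and
\begin{equation*}
|w(x)-w(x')|\lesssim M^{1/2}|x-x'|\langle N(x-x')\rangle^3\sqrt{g(x)g(x')}.
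\end{equation*}
By Schur's test, if $c$ is small,
\begin{equation*}
\big|\big\langle[w,\Sigma_N]Z,Z\big\rangle\big|\leq C(M/N)^{1/2}\int g|Z|^2\leq\frac14\int g|Z|^2.
\end{equation*}
The fluid velocity need not be smaller than $v$. However,
\begin{equation*}
|V_<||\nabla w|\leq\tfrac14v|\nabla w|+v^{-1}|V_<|^2|\nabla w|\leq\tfrac14g+CM^3|V_<|^2,
\end{equation*}
and $\|V_<Z\|_{L^2L^2}\lesssim\eps\|Z\|_Y$ by \eqref{d4}. Integrating \eqref{weighted} in time, we find
\begin{equation*}
\|\varphi Z\|^2_{L^2L^2}\lesssim M^{3/2}\big(\|Z(0)\|_{L^2}^2+\|\mathcal L_NZ\|_{Y^*}\|Z\|_Y\big)+M^3\eps^2\|Z\|_Y^2.
\end{equation*}
Since $M^{3/2}+M^3\lesssim M^{1/2}\langle M\rangle^{2\sigma}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropEnergy}]
Let $N$ be large. We apply Lemma \ref{Ghost} to $Z_N-J_N$. By \eqref{Ebounds} and Lemma \ref{NF},
\begin{equation*}
N^s\|Z_N\|_{Y_{cN}}\lesssim\A_N^0+\eps\A_N.
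\end{equation*}
By \eqref{invert} and \eqref{Ebounds}, the same bound holds for $N^s\|P_N\y\|_{Y_{cN}}$. If $\varphi$ is a free wave of frequency $M>cN$, then \eqref{Str} and \eqref{d3} give
\begin{equation*}
\frac{N^s\|\varphi P_N\y\|_{L^2L^2}}{M^{1/4}\langle M\rangle^\sigma}\lesssim M^{1/8-\sigma}N^s\|P_N\y\|_{L^4L^4}\lesssim\eps N^{-1/2}.
\end{equation*}
For bounded $N$, \eqref{Str} and \eqref{d3} give $\alpha_N\lesssim\eps$ directly. Thus, for all $N\geq1$,
\begin{equation*}
\alpha_N\leq C(\A_N^0+\eps N^{-1/2})+C\eps\A_N.
\end{equation*}
The map $\alpha\mapsto\A$ preserves positivity and is bounded on $\ell^\infty$ and on $\ell^2$. Since $\alpha\in\ell^\infty$ and $\eps$ is small, we can iterate this inequality. We obtain $\|\alpha\|_{\ell^2}\lesssim\|\A^0\|_{\ell^2}+\eps\lesssim\eps$, and hence $\|\y\|_{L^\infty H^s}\lesssim\eps$. Finally, by \eqref{d2},
\begin{equation*}
\|\Lambda\psi\|_{H^s}\lesssim\|u\|_{L^2}+\|V+B\zeta\|_{H^{s-1/2}}\lesssim\eps.\qedhere
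\end{equation*}
\end{proof}

\section{Technical estimates}\label{technical}

We begin with the phases \eqref{phase}. Consider the region where $|\xi+\eta|\approx M_0$, $|\eta|\approx M_1$ and $|\xi|\approx M_2$. Take as coordinates a frequency $\xi_l$ of size $M_{\min}$ and another one $\xi_h$ of size $M_{\max}$. We say that a symbol has {\it size $A$} if
\begin{equation*}
|\partial_{\xi_l}^\beta\partial_{\xi_h}^\gamma m|\lesssim_{\beta,\gamma}AM_{\min}^{-|\beta|}M_{\max}^{-|\gamma|}.
\end{equation*}
After multiplication by smooth dyadic cutoffs, such a symbol has a kernel of mass $O(A)$.

\begin{lemma}\label{Phase}
The symbol $1/\Phi_{\mu\nu}$ has size $M_{\min}^{-1/2}$. If $\nu=-$ and $M_1\leq2^{-20}M_2$, it has size $M_2^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\ell_1\leq\ell_2\leq\ell_3\leq\ell_1+\ell_2$ be the lengths of the three frequencies. Then $\Phi_{\mu\nu}=\pm\sqrt{\ell_1}\pm\sqrt{\ell_2}\pm\sqrt{\ell_3}$.

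If the last two signs agree, then $|\Phi_{\mu\nu}|\geq\sqrt{\ell_3}$. This includes the second case of the lemma. Since $\Phi_{\mu\nu}$ has size $M_{\max}^{1/2}$, its inverse has size $M_{\max}^{-1/2}$.

If the last two signs differ, then $|\Phi_{\mu\nu}|\geq\sqrt{\ell_1}/2$, because $\sqrt{\ell_3}-\sqrt{\ell_2}\leq\sqrt{\ell_1}/2$. By the mean value theorem, $\Phi_{\mu\nu}$ has size $M_{\min}^{1/2}$, so its inverse has size $M_{\min}^{-1/2}$.
\end{proof}

Next we expand the Dirichlet--Neumann operator. The fixed point argument and the principal symbol are classical, see for example \cite{ABZ,DIPP}. We need them in the form of kernel bounds. Let $\lambda_n$ be the symmetric $n$-linear Taylor coefficient of $\lambda$ in $\zeta$. We also use the formula \cite{CS}
\begin{equation}\label{G1}
G_1(h)f=-\nabla\cdot(h\nabla f)-|D|(h|D|f)
\end{equation}
for the term of degree one in $h$.

\begin{lemma}\label{DN}
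For $h$ small in $H^{s}$ we have $G(h)f=|D|f+\sum_{n\geq1}G_n(h,\dots,h)f$, with $G_n$ symmetric, and the following properties hold.

(i) $G(h)f-|D|f\in\Lambda\T_2$, as a series in $(h,\Lambda f)$.

(ii) $G(h)f\in\T^1$, as a series in $(h,f)$.

(iii) If $M_0\geq100(n+1)\max(M_1,\dots,M_n)$, then the operator
\begin{equation*}
G_n(P_{M_1}h_1,\dots,P_{M_n}h_n)P_{M_0}f-\lambda_n(\nabla P_{M_1}h_1,\dots,\nabla P_{M_n}h_n;D)P_{M_0}f
\end{equation*}
has a kernel of mass at most $C^n(M_1\cdots M_n)^2$.
\end{lemma}

\begin{proof}
{\bf Step 1.} For $z\leq0$ let $H=e^{z\langle D\rangle}h$, and flatten the domain by $y=z+H(x,z)$. The harmonic extension $\phi$ of $f$ then solves $\nabla_{x,z}\cdot(A\nabla_{x,z}\phi)=0$, where
\begin{equation*}
A=\begin{pmatrix}(1+H_z)I&-\nabla H\\-\nabla H^T&(1+|\nabla H|^2)/(1+H_z)\end{pmatrix}=:I+\Theta.
\end{equation*}
The matrix $\Theta$ is an analytic function of $\nabla_{x,z}H$ that vanishes at $0$.

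Let $\mathbb P$ be the orthogonal projection, in $L^2$ of the lower half-space, onto gradients of functions vanishing at $z=0$. Let $F_0=\nabla_{x,z}e^{z|D|}f$ and $S=\Theta\nabla_{x,z}\phi$. The weak formulation gives $\nabla_{x,z}\phi=F_0-\mathbb PS$. Testing against harmonic extensions, we get
\begin{equation}\label{Neumann}
\begin{gathered}
S=\sum_{l\geq0}\Theta(-\mathbb P\Theta)^lF_0,\\
G(h)f=|D|f+\int_{-\infty}^0e^{z|D|}\big(|D|S_z-\nabla\cdot S_x\big)\,dz.
\end{gathered}
\end{equation}
The series converges in $L^2$, also after expanding $\Theta$, because $\nabla_{x,z}H$ is small in $L^\infty$.

The Dirichlet Green function is $(2|D|)^{-1}(e^{-|z-z'||D|}-e^{(z+z')|D|})$. Hence $\mathbb PS$ is the sum of the local term $S_ze_z$ and of integrals in $z'$. Their kernels have the form $m(D)e^{-|z\mp z'||D|}$, where $m$ is homogeneous of degree $1$ and may depend on the sign of $z-z'$.

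{\bf Step 2.} For a multilinear operator $U(z)$ depending on $z\leq0$, let
\begin{equation*}
[U]:=\sum_{M\geq1}M\sup_z|P_MU(z)|,\qquad[U]':=\int_{-\infty}^0|U(z)|\,dz.
\end{equation*}
Then
\begin{equation*}
[UU']\lesssim[U][U'],\qquad[UU']'\lesssim[U]'[U'],\qquad[\mathbb PU]\lesssim[U]+[U]'.
\end{equation*}
For the last bound, the kernel of $P_Mm(D)e^{-\tau|D|}$ has mass $O(Me^{-cM\tau})$ if $M\geq2$, and mass $O(1)$ if $M=1$.

For an input $P_{M_j}h$ we have $[\nabla_{x,z}H]+[\nabla_{x,z}H]'\lesssim M_j^2$. For an input $P_{M_0}\Lambda f$ we have $[F_0]\lesssim M_0^{3/2}$. Let $S_n$ be the part of $S$ of degree $n$ in $h$. It is a sum of at most $C^n$ terms, with coefficients bounded by $C^n$. Therefore
\begin{equation*}
[S_n]+[S_n]'\leq C^nM_0^{3/2}(M_1\cdots M_n)^2.
\end{equation*}
By \eqref{Neumann}, $|P_M\Lambda^{-1}G_n|\lesssim M^{-3/2}[S_n]$ for $M\geq2$, and $|P_1\Lambda^{-1}G_n|\lesssim[S_n]'$. This proves (i).

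If the input is $P_{M_0}f$ instead, $M_0^{3/2}$ becomes $M_0^2$. For separated frequencies the output has frequency comparable to $M_*$, so $|G_n[\vec M]|\leq C^nM_*\pi^2$. This proves (ii).

{\bf Step 3.} Under the assumption in (iii), every intermediate output in \eqref{Neumann} has frequency comparable to $M_0$. We may therefore localize the multipliers in $\mathbb P$, and in the last integral, to this frequency. Apart from the local term, their kernels in $(x,z)$ are then $O(M_0^3\langle M_0(|x-x'|+|z-z'|)\rangle^{-10})$. The kernel of $F_0$ has mass $O(M_0)$, uniformly in $z$.

Each term of $G_n$, evaluated at $x$, is thus an integral over a chain of at most $n$ points starting from $(x,0)$. The factors $\nabla_{x,z}H$ are evaluated at the points of the chain. Replace these factors, one at a time, by their values at $(x,0)$. By the mean value theorem, each replacement produces a factor $\nabla^2_{x,z}H$ times a distance, which is at most the length of the chain. Each step of the chain gains a factor $M_0^{-1}$. So the total error has mass at most $C^n(M_1\cdots M_n)^2$.

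After the replacement, \eqref{Neumann} is the expansion of the Dirichlet--Neumann operator for the constant matrix $A(x,0)$. With $J=1+H_z(x,0)$, the decaying solutions of that problem are $e^{i\xi\cdot x'+\omega z}$, where
\begin{equation*}
\omega=\frac{J(i\zeta\cdot\xi+\lambda)}{1+|\zeta|^2}.
\end{equation*}
Their conormal derivative is $-i\zeta\cdot\xi+(1+|\zeta|^2)\omega/J=\lambda$. This proves (iii).
\end{proof}

Finally we prove the rules used in Section \ref{Energy}. A symbol $m$ has {\it order $e$} if it is supported in $\{|\xi|\approx N\}$ and $|\partial^\gamma m|\lesssim N^{e-|\gamma|}$. For such a symbol,
\begin{equation}\label{commutator}
[m(D),f]g(x)=-\int_{\R^2}\int_0^1\check m(y)\,y\cdot\nabla f(x-\theta y)\,g(x-y)\,d\theta\,dy,
\end{equation}
and $\int|y||\check m(y)|\,dy\lesssim N^{e-1}$.

\begin{lemma}\label{Calculus}
Let $f,g\in\T$ and $F\in\E^d$, and let $m$ have order $e$.

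(i) $P_N\T^d\subset\E^d$, $f_<F\in\E^d$, and $m(D)F\in\E^{d+e}$.

(ii) $[m(D),f_<]F\in\E_2^{d+e-1}$ and $((fg)_<-f_<g_<)F\in\E_2^{d-1}$. Changing the frequency of truncation in $f_<F$ by a factor of at most $8$ produces an error in $\E_2^{d-1}$.

(iii) If $f,g\in\T^d$, then $P_N(fg)-f_<P_Ng-g_<P_Nf\in\E_2^{d-1}$.

(iv) If $f$ is a component of $(V,B)$, then $P_NG(h)f-\Op(\lambda)P_Nf\in\E_2^{1/2}$.
\end{lemma}

\begin{proof}
The degree $n$ pieces of each expression are bounded by $C^n(NM_1\cdots M_n)^K$ for some $K$. Suppose that two of the inputs have frequency larger than $2^{-30}N/n$. Then $N\lesssim n\pi$. Writing $M_*=N(M_*/N)$, we see that \eqref{Eclass} holds with any prescribed order, after increasing $K$.

So we may assume that all inputs but one have frequency at most $2^{-30}N/n$. Since the output has spectrum in $\mathcal A_N$, the remaining input has frequency $M_*\approx N$. A factor that does not contain this input is unchanged by the truncation $(\cdot)_<$ and is annihilated by $P_N$. Its kernel, and the kernel of its gradient, have mass at most $C^n\pi^K$.

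In the expressions in (i) and (ii) that involve $F$, the large input must belong to $F$. Then (i) is immediate, the commutator bound follows from \eqref{commutator}, and the other two expressions in (ii) vanish.

In (iii), assume by symmetry that the large input belongs to $g$. The expression reduces to $[P_N,f]g$, and we use \eqref{commutator}.

In (iv), if the large input is $f$, then Lemma \ref{DN} (iii) and \eqref{commutator} show that the expression has order $0$. If the large input is $h$, the second term vanishes. The first term has order $1$ in $h$ by Lemma \ref{DN} (ii), and hence order $1/2$ in $\kappa(D)h$.
\end{proof}

\end{document}
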